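\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\osc}{osc}

\title[Compressible fluids with merely bounded density]{Critical well-posedness and weak--strong uniqueness for viscous compressible fluids with merely bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
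We solve the barotropic compressible Navier--Stokes equations uniquely, for short time and in any dimension $d\ge2$, when the initial density is merely bounded above and away from zero and the initial velocity lies in the critical Lorentz space $L^{d,1}$. No smallness or tangential regularity is assumed, and the pressure law is any locally Lipschitz function. The density estimate fails in $L^{d,s}$ for every $s>1$. On the torus, the solution is unique among all finite energy weak solutions of Lions and Feireisl. For $d=2,3$ we also prove uniqueness in the presence of vacuum, which settles the remaining, three-dimensional, case of a conjecture of Danchin and Mucha.
\end{abstract}
\maketitle

\noindent\textbf{Mathematics Subject Classification:} 35Q35 (primary); 76N10, 35A02, 35B65 (secondary).

\section*{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{NS}
\left\{\begin{array}{l}
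\pa_t\rho+\dv(\rho u)=0,\\[.5ex]
\pa_t(\rho u)+\dv(\rho u\otimes u)+\cL u+\na P(\rho)=0,\\[.5ex]
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0),
\end{array}\right.\qquad \cL:=-\mu\Delta-\lambda\na\dv,
\end{equation}
for the density $\rho$ and the velocity $u$ of a barotropic fluid. The domain $\Omega$ is either $\R^d$ or a flat torus $\T^d$, with $d\geq2$. The viscosities satisfy $\mu>0$ and $\lambda+\mu>0$, and a dilation of $(t,x)$ allows us to take $\lambda+\mu=1$. The pressure $P$ is locally Lipschitz on $[0,\infty)$ and need not be monotone.

Smooth data generate unique local solutions \cite{Nash}. Finite energy data generate global weak solutions when $P=\rho^\gamma$ with $\gamma>d/2$ \cite{Lions,FNP}. The two notions agree if the density of the strong solution has a sufficiently integrable gradient \cite{Ger,FJN}, a condition which rules out jumps. Solutions with bounded, possibly discontinuous, density were built for $d=2,3$ by Hoff \cite{H95} and Desjardins \cite{Des}. Their velocity gradient is only known to be in $BMO$. Hoff's uniqueness theorem \cite{H06} covers discontinuous densities when $P$ is linear.

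For general $P$ and $d$, Danchin, Fanelli and Paicu \cite{DFP} proved local existence when $\rho_0$ is close to a constant in $L^\infty$ and $u_0$ is subcritical. They obtained uniqueness when $\rho_0$ also has striated regularity, which makes $u$ Lipschitz. Liao and Zodji \cite{LZ} extended the striated theory to global solutions with large bulk viscosity. Danchin and Mucha \cite{DM} constructed solutions on $\T^2$ and $\T^3$ for any bounded $\rho_0\ge0$, proved uniqueness for linear $P$, and conjectured it for nonlinear laws. Very recently, Pescatore and Violini \cite{PV} proved this conjecture on $\T^2$ for $P\in C^1$, the competing solution being required to satisfy $\dv u\in L^1(0,T;L^\infty)$ and the energy equality.

We have three goals. The first is to remove from \cite{DFP} the smallness, the striated regularity and the subcriticality. The second is to prove uniqueness among weak solutions whose density is not even assumed to be bounded. The third is to treat vacuum in dimension three.

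As in \cite{H95,Has,DFP}, we use the material derivative, the effective flux and the effective velocity
\begin{equation}\label{defs}
\dot u:=\pa_tu+u\cdot\na u,\quad F:=\dv u-P(\rho),\quad w:=u-v,\quad v:=\na(\Delta-1)^{-1}P(\rho),
\end{equation}
which satisfy
\begin{equation}\label{ell}
\cL w=-\rho\dot u+v,\qquad \Delta F=\dv(\rho\dot u).
\end{equation}
In \cite{DFP}, the operator $\rho\pa_t+\cL$ is a perturbation of $\pa_t+\cL$, whence the smallness assumption. We compare it instead with the operator obtained by freezing $\rho$ \emph{in time only}. The mass equation makes $\rho$ continuous in time for a weak topology, and this suffices to run the method of Caffarelli and Peral \cite{CP} in the form given by Krylov \cite{Kry}. For rough densities that do not depend on time, see Xu \cite{Xu}.

The uniqueness proof is a relative energy argument. It uses an idea found in \cite{PV}: the difference of the pressures splits into a part that is small in $L^2$ and a part that is small in a negative Sobolev space, and the latter is absorbed by correcting the velocity. Negative norms of the density difference were used in \cite{H06,DM} and, for incompressible flows, in \cite{CSV,HSWZ}. The logarithmic losses are handled as by Yudovich \cite{Yud}. A general weak solution, however, has no usable flow. We replace the flow by a field of labels solving a transport equation, we truncate the density, and we show that the set where the density is too large or too small is controlled by the relative dissipation alone.

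The results are stated in Section \ref{s:results}, and Section \ref{s:tools} collects the tools. Existence is proved in Section \ref{s:exist}, uniqueness in Section \ref{s:uniq}, and optimality in Section \ref{s:sharp}. The linear estimate is proved in the Appendix.

\section{Main results}\label{s:results}

With $\mu_0:=\min(\mu,1)$, we write $\cL u=-\dv\bS(\na u)$, where
\begin{equation}\label{coer}
\bS(\mathsf A):=\mu \mathsf A-(\mu-\mu_0)\mathsf A^{T}+(1-\mu_0)(\operatorname{tr}\mathsf A)\Id,\qquad \bS(\mathsf A):\mathsf A\ge\mu_0|\mathsf A|^2 .
\end{equation}
We set $\chi:=1$ on $\T^d$ and $\chi(x):=\exp(-\sqrt{1+|x|^2})$ on $\R^d$.

\begin{defi}\label{d:bd}
A distributional solution of \eqref{NS} on $[0,T]$ is a \emph{bounded density solution} if $0\le\rho\in L^\infty$, $\sqrt{\chi\rho}\,u\in L^\infty_T(L^2)$, $\sqrt\chi\,(u,\na u)\in L^2_T(L^2)$ and, for almost all $t$,
\begin{multline}\label{EI}
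\frac12\int\chi\rho|u|^2(t)+\int_0^t\!\!\int\bigl(\bS(\na u)-P(\rho)\Id\bigr):\na(\chi u)\\
\le\frac12\int\chi\rho_0|u_0|^2+\frac12\int_0^t\!\!\int\rho|u|^2u\cdot\na\chi .
\end{multline}
If $\Omega=\R^d$, we also require $1/\rho\in L^\infty$ and $u\in L^2_T(L^\infty)$.
\end{defi}

The weight is there to allow infinite energy. On the torus, \eqref{EI} is equivalent to the usual energy inequality.

\begin{thm}\label{t:main}
Let $d\ge2$, $d<q<\infty$, and let $\Omega$ be $\R^d$ or $\T^d$. Assume that
\[
0<\inf\rho_0\le\sup\rho_0<\infty,\qquad\rho_0-1\in L^q,\qquad u_0\in L^{d,1}+L^q .
\]
Then there is $T>0$ such that \eqref{NS} has exactly one bounded density solution on $[0,T]$. Its density is bounded away from zero, $\sqrt t\,\|u(t)\|_{L^\infty}$ is bounded and tends to $0$ with $t$, and
\begin{equation}\label{reg}
\int_0^T\Bigl(\|u\|_{L^\infty}^2+\|\na w\|_{L^\infty}+\Theta^2+t^{-1/2}\Theta\Bigr)dt<\infty,
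\end{equation}
where $\Theta(t):=t^{1-\frac d{2q}}\|\Psi(t)\|_{L^q}$ and $\Psi:=|\dot u|+\sqrt t\,|\na\dot u|$.

Moreover, there is $c>0$, depending on $\rho_0$ only through $\inf\rho_0$, $\sup\rho_0$ and $\|\rho_0-1\|_{L^q}$, with the following property. If $u_0=u_0'+u_0''$ and $\|u_0'\|_{L^{d,1}}\le c$, then $T$ is bounded below in terms of these three numbers and of $\|u_0''\|_{L^q}$.
\end{thm}

For $d\ge2$, the solutions of \cite[Theorem 1.1]{DFP} are thus unique with no further assumption. Indeed, there $u_0\in\dot B^{2-2/r}_{p,r}+(L^p\cap L^\infty)$ with $p>d$ and $0<2-2/r<d/p$, so the data are admissible for some $q>p$. Those solutions satisfy $u\in L^\infty_T(L^q)\cap L^2_T(L^\infty)$, $\na u\in L^2_T(L^p)$ and $\dot u\in L^1_T(L^p)$. Hence they obey Definition \ref{d:bd}, with equality in \eqref{EI}.

We next enlarge the uniqueness class. Let $\Omega=\T^d$, and assume that
\begin{equation}\label{growth}
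C^{-1}s^\gamma\le P(s)\le Cs^\gamma\quad\text{for large }s,\qquad\text{with }\gamma>d/2 .
\end{equation}
Put $H(s):=s\int_1^s(P(s')-P(0))\,ds'/s'^2$.

\begin{defi}\label{d:fe}
A distributional solution of \eqref{NS} is a \emph{finite energy weak solution} if:
\begin{itemize}
\item $0\le\rho\in L^\infty_T(L^\gamma)$, $\sqrt\rho\,u\in L^\infty_T(L^2)$ and $u\in L^2_T(H^1)$;
\item $(\pa_t+u\cdot\na)\beta(\rho)=-\rho\beta'(\rho)\dv u$, with datum $\beta(\rho_0)$, for all $\beta\in C^1([0,\infty))$ that are constant for large arguments;
\item for almost all $t$,
\[
\int\Bigl(\frac12\rho|u|^2+H(\rho)\Bigr)(t)+\int_0^t\!\!\int\bS(\na u):\na u\le\int\Bigl(\frac12\rho_0|u_0|^2+H(\rho_0)\Bigr).
\]
\end{itemize}
\end{defi}

\begin{thm}\label{t:ws}
Let $d\ge2$ and let $P$ satisfy \eqref{growth}. Assume that $\rho_0$ is bounded above and away from zero, and that $u_0\in L^{d,1}(\T^d)$. Then every finite energy weak solution coincides on $[0,T]$ with the solution of Theorem \ref{t:main}.
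\end{thm}

Our third statement allows vacuum.

\begin{thm}\label{t:vac}
Let $\Omega=\T^d$ with $d\in\{2,3\}$, let $0\le\rho_0\in L^\infty$ with $\rho_0\not\equiv0$, and let $u_0\in L^2$. If a bounded density solution on $[0,T]$ satisfies
\begin{equation}\label{hoff}
u\in L^\infty_T(H^1),\qquad\sqrt\rho\,\dot u\in L^2_T(L^2),\qquad\sqrt t\,\dot u\in L^2_T(H^1),
\end{equation}
then it is the only bounded density solution with these data.
\end{thm}

The bounds \eqref{hoff} are those of the solutions of \cite{DM}, so the uniqueness conjecture stated there holds on $\T^3$ as well. For $d=2$ we recover the theorem of \cite{PV}, without the assumption on the divergence of the competitor.

The space $L^{d,1}$ is critical for the parabolic scaling of \eqref{NS}. It cannot be replaced by a larger Lorentz space $L^{d,s}$, such as $L^d$, in the last assertion of Theorem \ref{t:main} and the accompanying density bounds.

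\begin{prop}\label{p:sharp}
Let $\Omega=\R^d$, $\rho_0=1$, $1<s\le\infty$ and $0<\eps<1$. There is $u_0\in C_c^\infty$ with $\|u_0\|_{L^{d,s}}\le\eps$ for which no solution on $[0,\eps]$ has the regularity of Theorem \ref{t:main} and satisfies $\eps\le\rho\le1/\eps$.
\end{prop}

The following questions are not settled here.
\begin{enumerate}
\item Competitors with unbounded density are admitted only on the torus, and only if $\rho_0$ is bounded away from zero.
\item We have no result with initial vacuum for $d\ge4$.
\item Proposition \ref{p:sharp} concerns the density bounds. It does not exhibit two solutions with the same data.
\end{enumerate}

\section{Tools}\label{s:tools}

We write $D_t:=\pa_t+u\cdot\na$, and $2^*:=2d/(d-2)$, with $2^*=\infty$ if $d=2$. We denote by $\omega(y):=y\log(e+1/y)$ the log-Lipschitz modulus. It is increasing and satisfies Osgood's condition. For Osgood's lemma and the flows of log-Lipschitz fields, see \cite[Chapter 3]{BCD}.

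\subsection{A gradient estimate with rough density}
For $0<\tau\le1$, set
\[
[f]_{p,\tau}:=\Bigl(\frac2\tau\int_{\tau/2}^\tau\|f(t)\|_{L^p}^p\,dt\Bigr)^{1/p}.
\]

\begin{prop}\label{p:lin}
Let $2<p<\infty$. Let $\rho,u,\varphi,f,g$ be smooth on $[\tau/4,\tau]\times\Omega$, with $0<m\le\rho\le M$ and $|u|\le2\tau^{-1/2}$, and assume that
\begin{equation}\label{lin}
\pa_t\rho+\dv(\rho u)=0,\qquad\rho D_t\varphi+\cL\varphi=\dv f+g .
\end{equation}
Then, with a constant depending only on $m,M,p,\mu$ and $\Omega$,
\[
[\na\varphi]_{p,\tau}\les\sum_{\tau'\in\{\tau,\tau/2\}}\bigl(\tau^{-1/2}[\varphi]_{p,\tau'}+[f]_{p,\tau'}+\tau^{1/2}[g]_{p,\tau'}\bigr).
\]
\end{prop}

The proof is postponed to the Appendix.

\subsection{Labels}
For locally bounded $f$, the equation $D_tf=g$ is understood as $\pa_tf+\dv(fu)=f\dv u+g$, the initial datum being part of the weak formulation.

\begin{lem}\label{l:label}
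Let $u\in L^1_T(W^{1,1}_{\rm loc})$. If $\Omega=\R^d$, assume also that $u\in L^1_T(L^\infty)$.
\begin{enumerate}
\item[(i)] If a locally bounded vector $f$ solves $D_tf=g\in L^1_{\rm loc}$ and $\Phi\in C^1$, then $D_t\Phi(f)=\na\Phi(f)\cdot g$, with datum $\Phi(f(0))$.
\item[(ii)] There is a locally bounded Borel map $A:[0,T]\times\Omega\to\R^d$, with datum $A(0,x)=x$ (modulo the periods), having the following property. Let $\Phi(t,y)=\Phi_0(y)+\int_0^t\Phi_1(s,y)\,ds$, where $\Phi_0$ is Borel and locally bounded, and $\Phi_1$ is Borel with $\sup_y|\Phi_1|$ dominated by a function in $L^1(0,T)$. Then $D_t(\Phi(t,A))=\Phi_1(t,A)$, with datum $\Phi_0(A(0))$. On $\R^d$, $A-x$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL}, which needs no bound on $\dv u$. To include the datum, extend $u$ and $g$ by $0$, and $f$ by $f(0)$, to negative times.

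For (ii), mollify $u$ and solve $D_tA=0$ with datum $x$. On the torus we take the representative of $x$ in a fixed cell. A weak-$*$ limit solves the equation for $u$. By (i), the claim holds if $\Phi_0$ and $\Phi_1$ are smooth. The set of pairs $(\Phi_0,\Phi_1)$ for which it holds is closed under dominated pointwise convergence. The monotone class theorem concludes the proof.
\end{proof}

By (i), bounded density solutions have the renormalization property of Definition \ref{d:fe}.

\subsection{Negative Sobolev norms}
Here and in Section \ref{s:uniq}, $\|\cdot\|_p$ and $\|\cdot\|_{H^1}$ refer to the \emph{finite} measure $\chi\,dx$. We take $p\in[2,2^*)$ on the torus and $p=2$ on $\R^d$. For $\alpha\ge1$, define
\[
Z_\alpha\sigma:=(\na\psi,\alpha\psi),\qquad\psi:=(\Delta-\alpha^2)^{-1}\sigma .
\]
Uniformly in $\alpha$,
\begin{equation}\label{Z1}
\|Z_\alpha(\dv f+\alpha g)\|_p\les\|f\|_p+\|g\|_p,\qquad\|Z_\alpha\sigma\|_\infty\les\alpha^{-1}\|\sigma\|_\infty .
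\end{equation}
On the torus, the first bound is Mikhlin's theorem. On $\R^d$, test the equation with $\chi\psi$ and use $\Delta\chi\le\chi$. The second bound is Young's inequality. Since $\sigma=\dv\na\psi-\alpha^2\psi$, we deduce that
\begin{equation}\label{Z2}
\|Z_\alpha\sigma\|_2\les(\alpha'/\alpha)\|Z_{\alpha'}\sigma\|_2\qquad(1\le\alpha\le\alpha').
\end{equation}
We also have $\|Z_1\sigma\|_p\les\|\sigma\|_2$.

If $|\sigma|\les1$, then $Z_1\sigma$ is log-Lipschitz. By Calder\'on--Zygmund theory, $K:=|\na Z_1\sigma|$ has $L^k$ norm $O(k)$ on every unit ball, for $k\ge2$. Therefore
\begin{equation}\label{Z3}
\|Kf\|_p\les\|f\|_{H^1},\qquad\text{and}\qquad\|Kf\|_p\les\omega(\|f\|_p)\ \text{ if }|f|\les1 .
\end{equation}
The first bound is the local Sobolev embedding. For the second, use $\|Kf\|_p\les k\|f\|_p^{1-p/k}$ with $k=2p+\log(e+1/\|f\|_p)$. Finally, $\omega(y)\le y\log(e+1/\delta)+\omega(\delta)$ for all $\delta>0$. Hence, for any finite measure and any $\ell\geq1$,
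\begin{equation}\label{jensen}
\|\omega(|f|)\|_{L^\ell}\les\omega(\|f\|_{L^\ell}).
\end{equation}

\begin{lem}\label{l:neg}
Let $U\in L^1_T(L^\infty)$ with $\na U\in L^1_T(L^p(\chi\,dx))$, and let $\sigma$ be a bounded solution of $\pa_t\sigma+\dv(\sigma U)=\dv f+g$. Then $Z:=Z_\alpha\sigma$ satisfies
\[
\|(\pa_t+U\cdot\na)Z\|_p\les\bigl\||\na U|\,|Z|\bigr\|_p+\|f\|_p+\|Z_\alpha g\|_p .
\]
\end{lem}

\begin{proof}
With $\mathsf M:=\na U+\na U^T-(\dv U)\Id$, a direct computation gives
\[
\dv(\sigma U)=(\Delta-\alpha^2)(U\cdot\na\psi)-\dv(\mathsf M\na\psi)-\alpha^2\psi\dv U .
\]
Thus $(\pa_t+U\cdot\na)\psi=(\Delta-\alpha^2)^{-1}\bigl(\dv(\mathsf M\na\psi+f)+\alpha^2\psi\dv U+g\bigr)$. Apply $(\na,\alpha)$, commute $\na$ with $U\cdot\na$, and use \eqref{Z1}.
\end{proof}

\section{Existence for critical velocities and large density variations}\label{s:exist}

In this section norms are unweighted, periodic functions are regarded as functions on $\R^d$, and $P(1)=0$.

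\subsection{The size of the data}
Fix $s\in(1,2)$, close to $2$ in a way specified below. Set $k_\tau(x):=\tau^{-d/2}e^{-|x|/\sqrt\tau}$ and
\[
M_\tau\varphi:=(k_\tau*|\varphi|^s)^{1/s},\qquad n_p(\tau):=1+\|M_\tau u_0\|_{L^p},\qquad\kappa(\tau):=\tau^{\frac12-\frac d{2q}}n_q(\tau).
\]
We have $M_\tau\varphi\les M_{\tau'}\varphi$ for $\tau\le\tau'\le2\tau$. Also, the values of $M_\tau\varphi$ at two points within distance $\sqrt\tau$ are comparable. Hence
\begin{equation}\label{n}
\sqrt\tau\,n_\infty\les\kappa,\qquad n_{2p}^2\les n_pn_\infty,\qquad\sum_{j\ge0}\kappa(2^{-j}\tau)\les\int_0^{2\tau}\kappa(t)\,\frac{dt}t .
\end{equation}
By Young's inequality, $\|M_\tau(\varphi_1+\varphi_2)\|_{L^q}\les\tau^{-\frac d2(\frac1s-\frac1q)}\|\varphi_1\|_{L^s}+\|\varphi_2\|_{L^q}$. As $s<d<q$, we have $L^{d,1}=(L^s,L^q)_{\theta,1}$ with $\theta=(\frac1s-\frac1d)/(\frac1s-\frac1q)$. The definition of this space by the $K$-functional gives, for $u_0=u_0'+u_0''$ and $T\le1/2$,
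\begin{equation}\label{dini}
\int_0^{2T}\kappa(t)\,\frac{dt}t\les\|u_0'\|_{L^{d,1}}+T^{\frac12-\frac d{2q}}\bigl(1+\|u_0''\|_{L^q}\bigr).
\end{equation}
We can always make $\|u_0'\|_{L^{d,1}}$ small, since $L^{d,1}\cap L^q$ is dense in $L^{d,1}$. We choose $T$ so that \eqref{dini} is less than a small constant. In particular $\kappa\les1$ on $(0,T]$, and $\kappa(\tau)\to0$ as $\tau\to0$.

\subsection{A priori bounds for smooth solutions}
Let $P$ be smooth, and let $(\rho-1,u)$ be a solution with values in all the spaces $H^j$. We work on an interval $[0,T^*]\subset[0,T]$ on which
\begin{equation}\label{boot}
\tfrac12\inf\rho_0\le\rho\le2\sup\rho_0,\qquad\|\rho-1\|_{L^q}\le2\|\rho_0-1\|_{L^q}+1,\qquad\sqrt t\,\|u\|_{L^\infty}\le1 .
\end{equation}
The constants below depend on $P$ only through its Lipschitz norm on the range of $\rho$.

\begin{lem}\label{l:prop}
Let $2<p<\infty$, and let $\varphi$ be a smooth solution of \eqref{lin}, bounded in $L^p$ on $[0,T^*]$. For $\tau\le T^*$,
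\[
[\varphi]_{p,\tau}+\sqrt\tau\,[\na\varphi]_{p,\tau}\les\mathcal B(\tau):=\|M_\tau\varphi(0)\|_{L^p}+\sqrt\tau\,\sup_{t\le\tau}\bigl(\|f\|_{L^p}+\sqrt t\,\|g\|_{L^p}\bigr).
\]
\end{lem}

\begin{proof}
Fix $x$, and put $k:=k_\tau(x-\cdot)$ and $\langle\varphi\rangle:=(|\varphi|^2+\delta^2)^{1/2}$ with $\delta>0$. By \eqref{coer},
\[
\bS(\na\varphi):\na\bigl(\langle\varphi\rangle^{s-2}\varphi\bigr)\ge\bigl(\mu_0-C(2-s)\bigr)\langle\varphi\rangle^{s-2}|\na\varphi|^2 .
\]
We choose $s$ so that the coefficient is positive. Test \eqref{lin} with $k\langle\varphi\rangle^{s-2}\varphi$. Since $|\na k|\le\tau^{-1/2}k$ and $|u|\le t^{-1/2}$, Young's inequality gives, for $t\le\tau$,
\[
\frac d{dt}\int k\rho\langle\varphi\rangle^s\les\frac1{\sqrt{t\tau}}\int k\rho\langle\varphi\rangle^s+\delta^{s-2}\int k\bigl(|f|^2+\sqrt{t\tau}\,|g|^2\bigr).
\]
Apply Gronwall's lemma, and let $\delta^2$ tend to $\int_0^\tau\!\int k(|f|^2+\sqrt{t\tau}|g|^2)$. Then $M_\tau\varphi(t)\les M_\tau\varphi(0)+\delta$ at the point $x$. Taking the $L^p$ norm in $x$, we get $\|M_\tau\varphi(t)\|_{L^p}\les\mathcal B(\tau)$.

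Comparing $\varphi$ with its averages over balls of radius $\eps\sqrt\tau$ shows that
\[
\|\varphi\|_{L^p}\les\eps\sqrt\tau\,\|\na\varphi\|_{L^p}+\eps^{-d/s}\|M_\tau\varphi\|_{L^p}.
\]
Together with Proposition \ref{p:lin}, this gives
\[
[\varphi]_{p,\tau}\le C\eps\bigl([\varphi]_{p,\tau}+[\varphi]_{p,\tau/2}\bigr)+C_\eps\mathcal B(\tau).
\]
As $\mathcal B(\tau/2)\les\mathcal B(\tau)$ and $[\varphi]_{p,\tau}$ is bounded, iteration with $\eps$ small yields the bound on $\varphi$. Proposition \ref{p:lin} then gives the bound on $\na\varphi$.
\end{proof}

\subsubsection{Bounds for $u$ and $\dot u$}
Let $q\le p<\infty$. On the torus, any $p\in(2,\infty)$ is allowed. The lemma with $\varphi=u$ and $f=-P\Id$ gives
\begin{equation}\label{u}
[u]_{p,\tau}+\sqrt\tau\,[\na u]_{p,\tau}\les n_p(\tau).
\end{equation}
Write $\rho\dot u=\dv\Sigma$ with $\Sigma:=\bS(\na u)-P\Id$. Applying $\pa_t+\dv(u\,\cdot)$, as in \cite{H95}, we get
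\[
\rho D_t\dot u_i=\pa_j\bigl(D_t\Sigma_{ij}+\Sigma_{ij}\dv u-\Sigma_{ik}\pa_ku_j\bigr).
\]
Hence $\rho D_t\dot u+\cL\dot u=\dv f$ with $|f|\les|\na u|^2+|\na u|$. By \eqref{u} and \eqref{n}, $\tau^{3/2}[f]_{p,\tau}\les\kappa n_p$. Furthermore, testing $\rho\dot u=\dv\Sigma$ with $|\dot u|^{p-2}\dot u$ gives $\|\dot u\|_{L^p}^2\les\|\Sigma\|_{L^p}\|\na\dot u\|_{L^p}$. So $y_0(\tau):=\tau[\dot u]_{p,\tau}$ and $y_1(\tau):=\tau^{3/2}[\na\dot u]_{p,\tau}$ satisfy
\begin{equation}\label{y}
y_1(\tau)\les y_0(\tau)+y_0(\tau/2)+\kappa n_p,\qquad y_0(\tau)^2\les\sqrt\tau\,\bigl([\na u]_{p,\tau}+1\bigr)y_1(\tau).
\end{equation}
The second inequality gives $y_0\le\eps y_1+C_\eps n_p$. Iterating as above, we find
\begin{equation}\label{udot}
\tau[\Psi]_{p,\tau}\les y_0(\tau)+y_1(\tau)\les n_p(\tau).
\end{equation}

On $\T^d$ with $d\ge3$, we shall need the following refinement:
\begin{equation}\label{small}
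\tau[\Psi]_{d,\tau}\longrightarrow0\quad\text{as }\tau\to0 .
\end{equation}
Here $n_d\les1+\|u_0\|_{L^d}$. For a smooth periodic $\phi$, the field $u-\phi$ solves \eqref{lin} with $f=\bS(\na\phi)-P\Id$ and $g=-\rho u\cdot\na\phi$. Lemma \ref{l:prop} gives
\[
\sqrt\tau\,[\na u]_{d,\tau}\les\|u_0-\phi\|_{L^d}+C_\phi\sqrt\tau .
\]
By \eqref{y} and \eqref{udot}, first $y_0$ and then $y_1$ tend to $0$. The rate is uniform for data in a compact subset of $L^d$ whose functions $\kappa$ are dominated by a given one.

\subsubsection{Closing the estimates}
We use the Sobolev inequality
\begin{equation}\label{sob}
\|f\|_{L^\infty}\les\tau^{-\frac d{2q}}\bigl(\|f\|_{L^q}+\sqrt\tau\,\|\na f\|_{L^q}\bigr).
\end{equation}
By \eqref{ell}, $\|\na^2w\|_{L^q}\les\|\dot u\|_{L^q}+1$. Following a trajectory, we also see that $\|u\|_{L^\infty}$ varies on $[\tau/2,\tau]$ by at most $\int_{\tau/2}^\tau\|\dot u\|_{L^\infty}$. Therefore \eqref{u} and \eqref{udot} with $p=q$ give
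\begin{equation}\label{slab}
\sqrt\tau\sup_{[\tau/2,\tau]}\|u\|_{L^\infty}+\int_{\tau/2}^\tau\bigl(\|\na w\|_{L^\infty}+\|\na u\|_{L^q}\bigr)+\Bigl(\int_{\tau/2}^\tau\Theta^2\Bigr)^{1/2}\les\kappa(\tau).
\end{equation}
Summing over dyadic times with \eqref{n} yields \eqref{reg}. Since $\|\dv u\|_{L^\infty}\les\|\na w\|_{L^\infty}+1$, the integral $\int_0^{T^*}(\|\dv u\|_{L^\infty}+\|\dv u\|_{L^q})$ is bounded by a multiple of \eqref{dini}. If that quantity is small enough, the mass equation and \eqref{slab} improve all the inequalities in \eqref{boot} strictly. So \eqref{boot} holds up to time $T$, as long as the smooth solution exists.

\subsection{The proof of existence}
Mollify $P$, and mollify and cut off $\rho_0-1$ and $u_0$. By Minkowski's inequality, this does not increase $n_p$. The classical local theory (\cite{Nash}; see \cite[Chapter 10]{BCD} for arbitrary $d$) provides smooth solutions $(\rho^n,u^n)$.

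We first check that they exist up to time $T$. Omit the index $n$, and stay away from $t=0$, so that $\dot u\in L^2(W^{1,q})$. From $D_t\rho=-\rho(F+P(\rho))$ we get
\begin{equation}\label{gradrho}
\frac d{dt}\|\na\rho\|_{L^p}\les(1+\|\na u\|_{L^\infty})\|\na\rho\|_{L^p}+\|\na F\|_{L^p},\qquad q\le p\le\infty .
\end{equation}
We have $\|\na F\|_{L^q}\les\|\dot u\|_{L^q}$ and $\|\na u\|_{L^\infty}\les\|\na w\|_{L^\infty}+\log(e+\|\na\rho\|_{L^q})$. Hence $\na\rho\in L^\infty(L^q)$ and $\na u\in L^1(L^\infty)$. It follows that $\rho\dot u$ and $\na F$ belong to $L^2(W^{1,q})$, and \eqref{gradrho} with $p=\infty$ bounds $\na\rho$.

Now differentiate $j$ times the mass equation and $\rho\dot u+\cL u+\na P=0$. Use Moser's commutator estimates, together with
\[
\|\dot u\|_{H^{j-1}}\les\|u\|_{H^{j+1}}+(1+\|\dot u\|_{L^\infty})\|\rho-1\|_{H^j}.
\]
This bounds $\|(\rho-1,u)\|_{H^j}$ in terms of $\int(1+\|\na u\|_{L^\infty}+\|\na\rho\|^2_{L^\infty}+\|\dot u\|_{L^\infty}^2)\,dt$, which is finite. There is thus no breakdown before $T$.

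We now pass to the limit. We have $\pa_tu^n=\dot u^n-u^n\cdot\na u^n$ and $D_tF^n=\dv\dot u^n+O(|\na u^n|^2+|\na u^n|)$. So, away from $t=0$, both $u^n$ and $F^n$ are bounded in $L^q(W^{1,q})\cap W^{1,q}(L^q)$. The contribution of small times is uniformly small by \eqref{slab}. Along a subsequence, $u^n\to u$ in $L^2_T(C_{\rm loc})$ and $F^n\to F$ in $L^1_T(C_{\rm loc})$. The fields $u^n$ are bounded in $L^1_T(\text{log-Lip})$, so their flows $X^n$ converge locally uniformly to the flow $X$ of $u$.

The functions $R^n(t,y):=\rho^n(t,X^n(t,y))$ solve
\[
\pa_tR^n=-R^n\bigl(F^n(t,X^n)+P^n(R^n)\bigr),\qquad R^n(0)=\rho_0^n .
\]
Hence they converge, for almost every $y$ and uniformly in $t$, to some $R$. Let $\rho(t)\,dx$ be the image of $\rho_0\,dy$ by $X(t)$; this is the weak limit of $\rho^n(t)\,dx$. Put $\bar R:=R\circ X^{-1}$. For continuous $\Phi$ and a test function $\phi$,
\[
\int\Phi(\rho^n)\phi\,dx=\int\rho_0^n\,\frac{\Phi(R^n)}{R^n}\,\phi(X^n)\,dy\longrightarrow\int\rho\,\frac{\Phi(\bar R)}{\bar R}\,\phi\,dx .
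\]
The choice $\Phi=1$ gives $\rho=\bar R$. The choice $\Phi(\rho)=\rho^2$ then shows that $\rho^n(t)\to\rho(t)$ strongly in $L^2_{\rm loc}$. So $(\rho,u)$ solves \eqref{NS}.

The smooth solutions satisfy \eqref{EI} with equality. As $u^n$ is bounded in $L^2_T(L^\infty)$, this gives the weighted energy bounds of Definition \ref{d:bd}. Finally, \eqref{EI}, \eqref{boot}, \eqref{slab} and \eqref{small} pass to the limit by lower semicontinuity. With \eqref{dini}, this proves all of Theorem \ref{t:main} except uniqueness.

\section{Relative energy and uniqueness}\label{s:uniq}

We compare a reference solution $(r,U)$ with a solution $(\rho,u)$ having the same data. There are three cases, and in each we fix two exponents $p$ and $\ell$.
\begin{itemize}
\item[(T)] $\Omega=\T^d$, $(r,U)$ is the solution of Section \ref{s:exist}, and $(\rho,u)$ is a finite energy weak solution. We take $p=2\gamma/(\gamma-1)$ and $\ell=2$.
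\item[(V)] $(r,U)$ is as in Theorem \ref{t:vac}, and $(\rho,u)$ is a bounded density solution. We take $p=\ell=3$.
\item[(R)] $\Omega=\R^d$, both are bounded density solutions, and $(r,U)$ has the regularity of Theorem \ref{t:main}. We take $p=\ell=2$.
\end{itemize}
Case (T) includes the uniqueness part of Theorem \ref{t:main} on the torus, because $P$ may be modified above the supremum of the two densities. In all cases $p<2^*$, and the H\"older, Sobolev and Poincar\'e inequalities give
\begin{equation}\label{poinc}
\|\sqrt\rho f\|_2\les\|f\|_p\les\|f\|_{H^1}\les\|\na f\|_2+\|\sqrt\rho f\|_2 .
\end{equation}
We first prove that the solutions agree for short time. We may thus decrease $T\le1$ at will. We normalize $P(0)=0$.

\subsection{Construction of a corrector}

\subsubsection{The reference solution}
From now on, $\dot U,F,V,W,\Psi,\Theta$ refer to $(r,U)$, with $V$ and $W$ defined like $v$ and $w$ in \eqref{defs}. The momentum equation reads $r\dot U+\cL U+\na P(r)=0$. Set
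\[
\fa:=t^{-1/2}+\|\na W\|_\infty+\begin{cases}\Theta^2+t^{-1/2}\Theta&\text{in case (T)},\\ t\|\dot U\|_{H^1}^2&\text{in case (V)},\\ \Theta^2+t^{-1/2}\Theta+\|u\|_\infty^2+\|U\|_\infty^2&\text{in case (R)}.\end{cases}
\]
Then $\fa\in L^1(0,T)$. In case (V) this follows from \eqref{hoff} and from
\[
\|\na W\|_\infty\les1+\|r\dot U\|_4\les1+t^{-3/8}\|r\dot U\|_2^{1/4}\|\sqrt t\,\dot U\|_6^{3/4}.
\]
In all cases, $\|F\|_\infty+\|\dv U\|_\infty\les\fa$, and
\begin{equation}\label{LL}
|U(x)-U(y)|\les\fa\,|x-y|+\omega(|x-y|).
\end{equation}
In cases (T) and (R), \eqref{sob} gives $t\|\dot U\|_\infty\les\Theta$. By \eqref{ell}, the Littlewood--Paley block of $F$ at frequency $2^j$ is bounded by $C2^{-j}\|\dot U\|_\infty$. We use this for $2^j\ge t^{-1/2}$, and $\|F\|_\infty\les\fa$ for the lower frequencies. This gives
\begin{equation}\label{F1}
|F(x)-F(y)|\les\fa\,\omega\bigl(|x-y|/\sqrt t\,\bigr).
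\end{equation}
In case (V), we use instead Morrey's inequality on the ball $B(x,2|x-y|)$. With $\mathcal M$ the maximal operator,
\begin{equation}\label{F2}
|F(x)-F(y)|\les K_F(x)|x-y|,\qquad K_F:=(\mathcal M|\na F|^4)^{1/4},\qquad\|K_F\|_6\les\|\dot U\|_{H^1}.
\end{equation}

Let $X$ be the flow of $U$. Since $\dv U\in L^1_T(L^\infty)$, the theory of \cite{DL} shows that $X^{\pm1}$ preserve null sets and that $R(t,y):=r(t,X(t,y))$ solves
\begin{equation}\label{R}
\pa_tR=-R\bigl(F(t,X)+P(R)\bigr),\qquad R(0,y)=\rho_0(y),
\end{equation}
for almost all $y$. We redefine $\rho_0$ and $R$ as $0$ on a Borel null set of labels. Then $R$ is Borel, and \eqref{R} and $0\le R\le\sup r$ hold for \emph{every} $y$. The map $X^{-1}$ is the locally uniform limit of the inverse flows of the mollified fields. Hence it has the property of Lemma \ref{l:label}(ii) for the field $U$.

\subsubsection{Truncation}
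Fix $M\ge\max(1,e^2\sup r)$. In cases (V) and (R), we also require $M\ge\sup\rho$. In case (T), we choose $M$ so that $P(s)\ge P(M)$ for $s\ge M$, and we set $m:=e^{-2}\inf r$. In case (R), we set $m:=\inf\rho$.

Let $\beta$ be smooth, with $0\le\beta'\le1$, $\beta(s)=s$ on $[0,M]$ and $\beta'=0$ on $[2M,\infty)$. Then $\rho^\flat:=\beta(\rho)$ satisfies
\begin{equation}\label{S}
\pa_t\rho^\flat+\dv(\rho^\flat u)=S:=\bigl(\beta(\rho)-\rho\beta'(\rho)\bigr)\dv u,\qquad|S|\les\mathbf 1_{\{\rho>M\}}|\dv u| .
\end{equation}
We also set
\[
P^\flat(s):=P(\min(s,M)),\qquad P^\sharp:=P-P^\flat,\qquad H^\sharp(s):=s\int_0^s\frac{P^\sharp(s')}{s'^2}\,ds' .
\]
In case (T), \eqref{growth} gives $0\le P^\sharp(s)\les H^\sharp(s)+\mathbf 1_{\{s>M\}}$. In the other cases $\rho^\flat=\rho$, and $S$, $P^\sharp(\rho)$ and $H^\sharp(\rho)$ vanish.

\subsubsection{The corrector}
Let $A$ be the label field of $u$ given by Lemma \ref{l:label}. For any bounded Borel function $g$ on $\Omega$, put
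\[
\sigma_g:=\rho^\flat g(A)-r\,g(X^{-1}).
\]
By Lemma \ref{l:label} and \eqref{S},
\begin{equation}\label{sg}
\pa_t\sigma_g+\dv(\sigma_gU)=-\dv\bigl(\rho^\flat g(A)(u-U)\bigr)+S\,g(A),\qquad\sigma_g(0)=0 .
\end{equation}
Let $h(s):=P(s)/s$ for $s>0$, and $h(0):=0$. This function is bounded on $[0,2M]$, and Lipschitz with respect to $\log s$ on $(0,2M]$. So $g_t:=h(R(t,\cdot))$ is bounded and, by \eqref{R}, absolutely continuous in $t$, with $|\pa_tg_t|\les\fa$. Define
\[
\wt r:=R(t,A),\qquad Y:=X(t,A),\qquad\eta:=\rho^\flat-\wt r,\qquad\sigma:=\sigma_{g_t}=\rho^\flat h(\wt r)-P(r).
\]
The function $\sigma$ solves \eqref{sg} with $g=g_t$ and the additional source $\sigma_{\pa_tg_t}$. Finally, we set
\[
(z,\psi):=Z_1\sigma,\qquad\wt U:=U+z,\qquad e:=u-\wt U,\qquad\wt P:=P(r)+\sigma+\psi .
\]
Since $z=\na\psi$ and $\dv z=\sigma+\psi$, we have
\begin{equation}\label{Ut}
\cL\wt U+\na\wt P=-r\dot U,\qquad\dv\wt U=F+\wt P,\qquad\wt P=P(\wt r)+\eta\,h(\wt r)+\psi .
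\end{equation}
In particular $\|\dv\wt U\|_\infty\les\fa$. Moreover $\na e\in L^2_T(L^2(\chi\,dx))$. Because $\wt r\le M/2$, we have $|\eta|\ge M/2$ wherever $\rho>M$. Consequently,
\begin{equation}\label{eta0}
|P^\flat(\rho)-\wt P|\les|\eta|+|\psi|,\qquad|\rho\beta'(\rho)-\wt r|\les|\eta| .
\end{equation}

\subsection{Estimates for the densities}
In case (T), define $B\ge0$ by
\[
B(t)^2:=\bigl|\{\rho(t)\notin[m,M]\}\bigr|+\int(\rho-\rho^\flat)(t).
\]
In the other cases, set $B:=0$.

\begin{lem}\label{l:bad}
For small $t$, we have $B(t)\les\int_0^t\|\na e\|_2$ and $\|S\|_2\les\|\na e\|_2+\fa B$.
\end{lem}

\begin{proof}
Only case (T) needs a proof. Choose a $C^1$ function $j$ with values in $[0,1]$ and $|sj'(s)|\le1$, equal to $0$ on $[\inf r,\sup r]$ and to $1$ outside $(m,M)$. Let $\Lambda(t):=\int_0^t\|\dv\wt U\|_\infty$. We may assume that $\Lambda\le1/2$.

The function $\theta:=(j(\rho)-\Lambda)_+$ vanishes initially and satisfies $D_t\theta^2\le2\theta|\dv e|$. Since $0\le\theta\le1$,
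\[
\frac d{dt}\int\theta^2\le\int\theta^2|\dv u|+2\int\theta|\dv e|\les\fa\|\theta\|_2^2+\|\theta\|_2\|\na e\|_2 .
\]
Thus $\|\theta(t)\|_2\les\int_0^t\|\na e\|_2$. As $\theta\ge1/2$ where $\rho\notin[m,M]$, this bounds the measure of that set. Next, by conservation of mass and \eqref{S},
\[
\int(\rho-\rho^\flat)(t)=-\int_0^t\!\!\int S\les\int_0^t\bigl(\|\theta\|_2\|\na e\|_2+\fa\|\theta\|_2^2\bigr)\les\Bigl(\int_0^t\|\na e\|_2\Bigr)^2 .
\]
The bound on $S$ follows from \eqref{S}.
\end{proof}

We introduce the relative energy
\[
\cE:=\int\chi\Bigl(\frac12\rho|e|^2+H^\sharp(\rho)\Bigr),\qquad G(t)^2:=\operatorname*{ess\,sup}_{[0,t]}\cE+\int_0^t\|\na e\|_2^2 .
\]
It is bounded. Indeed, in case (T), $\int\rho|U|^2\les\|U\|_2^2+B^2\|U\|_\infty^2$ and $B^2\les t$. Lemma \ref{l:bad} and \eqref{poinc} give
\begin{equation}\label{src}
B(t)+\int_0^t\bigl(\|e\|_{H^1}+\|S\|_2\bigr)\les\sqrt t\,G(t).
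\end{equation}
With $\zeta:=\operatorname{dist}(x,Y)$, which is bounded, we define
\[
D(t):=\sup_{|g|\le1}\|Z_1\sigma_g(t)\|_p,\qquad\Xi(t):=\|(\rho^\flat)^{1/\ell}\zeta(t)\|_\ell,\qquad\wt D(t):=\|Z_{1/\sqrt t}\,\sigma_1(t)\|_2 .
\]
In case (V), we replace $\wt D$ by $0$. Note that $\sigma_1=\rho^\flat-r$ and that $\|(z,\psi)\|_p\les D$. Our functional is
\[
N(t):=G(t)+\operatorname*{ess\,sup}_{0<s\le t}\Bigl(\|\eta(s)\|_2+\frac{D(s)+\Xi(s)}{\sqrt s}+\frac{\wt D(s)}s\Bigr).
\]

\begin{lem}\label{l:N}
The function $N$ is bounded, and $N(t)\les G(t)+\int_0^t\fa\,\omega(N)$.
\end{lem}

\begin{proof}
In case (R), differentiating the weight in a transport estimate costs a factor $\|u\|_\infty$ or $\|U\|_\infty$, and both are bounded by $\fa$.

\emph{Negative norms.} Let $|g|\le1$ and $Z:=Z_\alpha\sigma_g$. We apply Lemma \ref{l:neg} to \eqref{sg}, write $\na U=\na W+\na V$, and use \eqref{Z3} for $\na V$. For $k\in\{2,p\}$, we get
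\begin{equation}\label{Zg}
\|Z(t)\|_k\les\int_0^t\Bigl(\fa\|Z\|_k+\omega(\|Z\|_k)+\|\rho^\flat(e+z)\|_k+\|Z_\alpha(Sg(A))\|_k\Bigr).
\end{equation}
Take first $\alpha=1$ and $k=p$. The last two terms are bounded by $C(\|e\|_{H^1}+D+\|S\|_2)$. Since $Z$ and $z$ are bounded, Gronwall's lemma and \eqref{src} give $D(t)\les\sqrt t$.

Take next $g=1$, $k=2$ and $\alpha=t^{-1/2}$, where $t$ is the fixed final time. The last two terms are now bounded by $C(\cE^{1/2}+D+\sqrt t\,\|S\|_2)$. Hence $\wt D(t)\les t$.

\emph{Displacement.} By Lemma \ref{l:label}, $D_tY=U(t,Y)$. Approximating the distance by smooth functions, we get $D_t\zeta\le|u-U(t,Y)|$. By \eqref{S} and \eqref{LL},
\[
\frac d{dt}\Xi^\ell\les\int\chi\rho^\flat\zeta^{\ell-1}\bigl(|e|+|z|+\fa\zeta+\omega(\zeta)\bigr)+\int\chi|S|\zeta^\ell .
\]
The last integral occurs only in case (T), where $\ell=2$. It is bounded by $C\|S\|_2\,\Xi$, because $\rho^\flat\ge M$ wherever $S\neq0$. Using \eqref{jensen}, we obtain
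\begin{equation}\label{Xi}
\Xi(t)\les\int_0^t\bigl(\fa\,\Xi+\omega(\Xi)+\|e\|_{H^1}+D+\|S\|_2\bigr).
\end{equation}
In particular $\Xi(t)\les\sqrt t$. As $\eta$ is bounded, so is $N$.

We now return to \eqref{Zg} and \eqref{Xi}, and insert $D(s)+\Xi(s)\le\sqrt s\,N(s)$. For the estimate of $\wt D(t)$, we use \eqref{Z2} to get
\[
\|Z_{1/\sqrt t}\,\sigma_1(s)\|_2\les\sqrt{t/s}\;\wt D(s)\le tN(s)\qquad(s\le t).
\]
We also note that $\omega(\delta y)\les\delta\log(e+1/\delta)\,\omega(y)$, and that $\log(e+1/t)\les s^{-1/2}\le\fa(s)$ for $s\le t$. With \eqref{src}, this yields
\[
\frac{D(t)+\Xi(t)}{\sqrt t}+\frac{\wt D(t)}t\les G(t)+\int_0^t\fa\,\omega(N).
\]

\emph{Compression.} By \eqref{R} and Lemma \ref{l:label}, $\eta(0)=0$ and
\[
D_t\eta=-\rho\beta'(\rho)\dv u+\wt r\bigl(F(Y)+P(\wt r)\bigr).
\]
We insert $\dv u=\dv e+F+\wt P$, and use \eqref{Ut}, \eqref{eta0} and $\rho\beta'(\rho)\les\rho^\flat$. This gives
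\[
|D_t\eta|\les|\dv e|+|\psi|+\fa|\eta|+\rho^\flat|F-F(Y)| .
\]
In cases (T) and (R), \eqref{F1} and \eqref{jensen} give
\[
\|\rho^\flat(F-F(Y))\|_2\les\fa\,\omega(\Xi/\sqrt t\,)\le\fa\,\omega(N).
\]
In case (V), \eqref{F2} bounds the same norm by $C\|\dot U\|_{H^1}\Xi\les\fa N$. Finally, $\int\chi\eta^2|\dv u|\les\fa\|\eta\|_2^2+\|\eta\|_2\|\na e\|_2$, since $\eta$ is bounded. The $L^2$ estimate for the transport equation therefore gives $\|\eta(t)\|_2\les G(t)+\int_0^t\fa\,\omega(N)$.
\end{proof}

Applying Lemma \ref{l:neg} to $\sigma$, we also get
\[
\|(\pa_t+U\cdot\na)z\|_p\les\fa D+\omega(D)+\|e\|_{H^1}+\|S\|_2 .
\]
Here we used $\|Z_1\sigma_{\pa_tg_t}\|_p\les\fa D$. By \eqref{Z3} and $u-U=e+z$, it follows that
\begin{equation}\label{Dz}
\bigl\|D_tz+z\cdot\na U+e\cdot\na V\bigr\|_p\les\|e\|_{H^1}+\fa\,\omega(N).
\end{equation}

\subsection{The relative energy inequality}

\begin{lem}\label{l:rel}
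For almost all $t$,
\begin{multline}\label{rel}
\cE(t)+\int_0^t\!\!\int\bigl(\bS(\na e)-(P^\flat(\rho)-\wt P)\Id\bigr):\na(\chi e)\le\int_0^t\!\!\int\Bigl(\frac12\rho|e|^2u\cdot\na\chi-P^\sharp(\rho)\dv\wt U\Bigr)\\
-\int_0^t\!\!\int\chi\rho\,e\cdot\bigl(D_tz+(u-U)\cdot\na U\bigr)-\int_0^t\!\!\int\chi(\rho-r)\,\dot U\cdot e .
\end{multline}
\end{lem}

\begin{proof}
In case (T), the function $H^\flat:=H-H^\sharp$ is affine on $[M,\infty)$ and satisfies $s(H^\flat)'-H^\flat=P^\flat$. Approximating it near $s=0$ and renormalizing, we get $\frac d{dt}\int H^\flat(\rho)=-\int P^\flat(\rho)\dv u$. So in all cases \eqref{EI} holds with $P^\flat$ in place of $P$, and with $\int\chi H^\sharp(\rho(t))$ added on the left.

Let $0<s<t$. On $[s,t]$ and for the measure $\chi\,dx$, we have
\[
\pa_t\wt U\in L^1(L^p),\qquad\dv\wt U\in L^1(L^\infty),\qquad\na\wt U\in L^2(L^k)\ \text{ for all }k<\infty .
\]
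Also, $\wt U$ is bounded in cases (T) and (R), and belongs to $L^\infty(L^6)$ in case (V). On the other side, $\rho u\in L^\infty(L^{p'})$, $P(\rho)\in L^\infty(L^1)$, and $\rho u\otimes u\in L^2(L^{1+\delta})$ for some $\delta>0$. By mollification, we may thus test the momentum equation with $\chi\wt U$, and the mass equation with $\chi|\wt U|^2/2$, on $[s,t]$.

Subtract the first identity from the energy inequality and add the second. Then use the first equation of \eqref{Ut}, tested with $\chi e$, and $D_t\wt U=\dot U+(u-U)\cdot\na U+D_tz$. We obtain \eqref{rel} with integrals over $[s,t]$, up to an error
\[
\int\chi\Bigl(\frac12\rho|\wt U|^2-\rho u\cdot\wt U\Bigr)(s)+\frac12\int\chi\rho_0|u_0|^2+o(1)\qquad(s\to0).
\]
The estimates of the next subsection show that the integrands in \eqref{rel} are integrable up to time $0$. It remains to see that the error tends to $0$. Since $\rho$ and $\rho u$ are weakly continuous and $\|\sqrt\rho u\|_2$ is bounded, it suffices to show that, for $\phi\in C_c^\infty(\Omega)$,
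\begin{equation}\label{layer}
\limsup_{s\to0}\int\chi\rho\,|\wt U-\phi|^2(s)\les\|u_0-\phi\|_2^2 .
\end{equation}
The contribution of $z$ is $O(D^2)=O(s)$. In cases (T) and (R), inequality \eqref{EI} for $(r,U)$ and weak continuity give $\limsup\int\chi r|U-\phi|^2\le\int\chi\rho_0|u_0-\phi|^2$. As $r$ is bounded below, this controls the contribution of $\rho^\flat$. That of $\rho-\rho^\flat$ is at most $CB^2(1+\|U\|_\infty^2)\les s(1+\|U(s)\|_\infty^2)$, which tends to $0$.

In case (V), the family $U(s)$ is precompact in $L^2$. Each of its limit points $U_*$ as $s\to0$ satisfies $\rho_0U_*=\rho_0u_0$. Since $\rho(s)$ converges weakly-$*$ to $\rho_0$, \eqref{layer} follows.
\end{proof}

\subsection{The proof of uniqueness}
By \eqref{eta0}, \eqref{Dz} and \eqref{poinc}, all the terms of \eqref{rel} other than $\cE$, the dissipation $\int\chi\,\bS(\na e):\na e$ and the last one have a spatial integral bounded by
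\begin{equation}\label{good}
CN\|\na e\|_2+C\fa N\omega(N).
\end{equation}
Here we used $\int P^\sharp(\rho)\les\cE+B^2$ and $\int\chi\rho|e|^2|\na W|\les\fa\,\cE$. The last term of \eqref{rel} splits according to $\rho-r=(\rho-\rho^\flat)+\sigma_1$. The first part occurs only in case (T), and
\[
\int(\rho-\rho^\flat)|\dot U||e|\le B\|\dot U\|_\infty\|\sqrt\rho\,e\|_2\les t^{-1/2}\Theta N^2\le\fa N^2 .
\]
We are left with $I:=\int\chi\sigma_1\dot U\cdot e$.

In case (V), the embedding $H^1\subset L^6$ gives
\[
|I|\les D\,\|\dot U\cdot e\|_{W^{1,3/2}}\les\sqrt t\,\|\dot U\|_{H^1}N\|e\|_{H^1}\le\fa^{1/2}N\|e\|_{H^1}.
\]

In cases (T) and (R), let $Z:=Z_{1/\sqrt t}\,\sigma_1(t)$. Then $\|Z\|_2\le tN$, and $|Z|\les\sqrt t$ by \eqref{Z1}. Integrating by parts,
\[
|I|\les\int\chi|Z||\dot U||\na e|+t^{-1/2}\int\chi|Z|\,\Psi\,|e| .
\]
The first integral is bounded by $C\Theta N\|\na e\|_2$. For the second, partition $\Omega$ into cubes of side comparable to $\sqrt t$. Call a cube $Q$ \emph{good} if $\rho\ge m$ on at least half of it. On a good cube, the Poincar\'e and Sobolev inequalities give
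\[
\|e\|_{L^{2q/(q-2)}(Q)}\les t^{\frac12-\frac d{2q}}\bigl(\|\na e\|_{L^2(Q)}+t^{-1/2}\|\sqrt\rho\,e\|_{L^2(Q)}\bigr).
\]
Apply H\"older's inequality on each cube, and the Cauchy--Schwarz inequality to the sum. The good cubes then contribute at most $C\Theta N(\|\na e\|_2+t^{-1/2}N)$.

In case (R), all cubes are good. In case (T), the other cubes have total measure at most $2B^2$, and $B^2\les t\int_0^t\|\na e\|_2^2=o(t)$. If $d=2$, there are therefore none of them for small $t$. If $d\ge3$, the bound $|Z|\les\sqrt t$ and the embedding $H^1\subset L^{2^*}$ show that they contribute at most $C\|\Psi\|_d\,B\,\|e\|_{H^1}$.

To integrate this last quantity over $[0,t]$, put $\tau_j:=2^{-j}t$, and let $\delta_j$ be the norm of $e$ in $L^2(\tau_{j+1},\tau_j;H^1)$. By \eqref{small},
\begin{equation}\label{eps}
\eps(t):=\sup_{\tau\le t}\sqrt\tau\,\|\Psi\|_{L^2(\tau/2,\tau;L^d)}\longrightarrow0\quad\text{as }t\to0 .
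\end{equation}
By Lemma \ref{l:bad}, $B\les\sqrt{\tau_j}\sum_{i\ge j}2^{(j-i)/2}\delta_i$ on $[0,\tau_j]$. Hence
\[
\int_0^t\|\Psi\|_d\,B\,\|e\|_{H^1}\les\eps(t)\sum_{j\ge0}\sum_{i\ge j}2^{(j-i)/2}\delta_i\delta_j\les\eps(t)\,G(t)^2 .
\]

We collect these bounds and \eqref{good} in \eqref{rel}. By \eqref{coer}, Young's inequality and $\Theta^2\le\fa$, we obtain for small $t$
\[
G(t)^2\les\int_0^t\fa\,N\omega(N)\le N(t)\int_0^t\fa\,\omega(N).
\]
Together with Lemma \ref{l:N}, this gives $N(t)\les\int_0^t\fa\,\omega(N)$. Osgood's lemma shows that $N=0$ for small times. Then $e=0$ by \eqref{poinc}, $z=0$ and $\rho^\flat=r$ because $D=0$, and $\rho=\rho^\flat$ because $B=0$. Thus $(\rho,u)=(r,U)$ for small times.

Finally, suppose that the two solutions agree on $[0,t_0]$, with $t_0>0$. Multiplying its momentum equation by $\chi U$, we see that $(r,U)$ satisfies the energy \emph{equality} between positive times. The argument for \eqref{layer}, applied to $(r,U)$, extends this equality to the initial time. Hence $(\rho,u)$ satisfies the energy inequality starting from $t_0$. The assumptions on $(r,U)$ remain true when the time origin is moved to $t_0$. This includes \eqref{eps}, since $\Psi\in L^2(L^q)$ away from $t=0$. So the solutions agree beyond $t_0$, and hence on the whole interval. Theorems \ref{t:main}, \ref{t:ws} and \ref{t:vac} are proved. \qed

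\section{Optimality of the Lorentz exponent}\label{s:sharp}

We prove Proposition \ref{p:sharp}. The computation is a radial form of the one used by Lions \cite{Lions} and Desjardins \cite{Des} to bound the density. In this section $r=|x|$.

Take $u_0=-\delta\,\theta(r)x/r^2$. Here $\theta$ is smooth, has values in $[0,1]$, is supported in $(2^{-n-1},1)$, and equals $1$ on $[2^{-n},1/2]$. Then $\|u_0\|_{L^{d,s}}\le C\delta n^{1/s}$. Choose $\delta=\eps n^{-1/s}/C$. Since $s>1$,
\[
\Lambda_n:=\int_0^1\delta\,\theta(r)\,\frac{dr}r\longrightarrow\infty\quad\text{as }n\to\infty .
\]
Suppose that a solution as in the statement exists. Below, $C_\eps$ does not depend on $n$. By uniqueness (case (R)), the solution is invariant under $O(d)$. So $u=\mathsf u(t,r)x/r$ with $\mathsf u(t,0)=0$, and
\[
\pa_t(\rho\mathsf u)+\pa_r(\rho\mathsf u^2)+(d-1)\frac{\rho\mathsf u^2}r=\pa_rF,\qquad F=\pa_r\mathsf u+(d-1)\frac{\mathsf u}r-P(\rho).
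\]
Let $\zeta=\zeta_1^4$, where $\zeta_1$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Test the equation with $\zeta(r)\min(r/\delta',1)$ and let $\delta'\to0$. This is legitimate because $\mathsf u$ and $F$ are continuous in $r$, and $\|u\|_{L^\infty}^2+\|F\|_{L^\infty}$ is integrable in time. We get
\[
\frac d{dt}\int_0^\infty\rho\mathsf u\,\zeta\,dr+(d-1)\int_0^\infty\rho\mathsf u^2\,\frac\zeta r\,dr\le-F(t,0)+\int_1^2\Bigl(\mathsf u\Bigl(\zeta''-\frac{d-1}r\zeta'\Bigr)+P(\rho)\zeta'\Bigr)dr .
\]
Since $|\zeta'|^2+|\zeta''|^2\les\zeta$ and $\eps\le\rho\le1/\eps$, the last integral is at most the quadratic term on the left, plus $C_\eps$. By \eqref{R}, we have $|\int_0^tF(t',X(t',y))\,dt'|\le C_\eps$ for almost all $y$. By continuity this also holds at $y=0$, which is a fixed point of the flow. Therefore
\[
\int_0^\infty\rho\mathsf u\,\zeta\,dr\le-\Lambda_n+C_\eps\qquad\text{on }[0,\eps].
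\]
On the other hand, the mass equation gives
\[
\int_0^\eps\rho\mathsf u\,(t,r)\,dt=r^{1-d}\int_0^r\bigl(1-\rho(\eps,r')\bigr)r'^{\,d-1}\,dr'\ge-\frac r\eps .
\]
These two bounds are incompatible for large $n$. \qed

\appendix
\section{Proof of Proposition \ref{p:lin}}

Let $Q_R(t,x):=(t-R^2,t]\times B(x,R)$ and $Q_R:=Q_R(0,0)$. We denote by $\osc_Qf$ the mean value over $Q$ of $|f-f_Q|$, where $f_Q$ is the mean value of $f$.

\begin{lem}\label{l:osc}
There is a constant $C_0$, depending only on $m,M,\mu,d$, with the following property. For each $\theta\in(0,1/2)$ there is $\eps>0$ such that, if \eqref{lin} holds in $Q_1$ with $m\le\rho\le M$ and $|u|\le\eps$, then
\[
\osc_{Q_\theta}\na\varphi\le C_0\theta^{1/2}\|\na\varphi\|_{L^2(Q_1)}+\eps^{-1}\|(f,g)\|_{L^2(Q_1)} .
\]
\end{lem}

\begin{proof}
\emph{Frozen density.} Let $\varphi\in L^2(H^1)$ solve $a(x)\pa_t\varphi+\cL\varphi=0$ in $Q_1$, where $a$ is measurable and $m\le a\le M$. All its time derivatives solve the same equation. Mollify in time, and test with $k^2\varphi$ and $k^2\pa_t\varphi$, where $k$ is a cut-off. By induction, this bounds each $\pa_t^j\varphi$ in $L^\infty(L^2)$ on $Q_{3/4}$.

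Now $\cL\pa_t^j\varphi=-a\,\pa_t^{j+1}\varphi$. A finite number of applications of the interior $W^{2,p}$ estimates for $\cL$ and of the Sobolev embedding bounds $\varphi$ and $\pa_t\varphi$ in $L^\infty(W^{2,2d})$ on $Q_{1/2}$. Thus $\na\varphi$ is $C^{1/2}$ in $x$ and Lipschitz in $t$, and
\begin{equation}\label{frozen}
\osc_{Q_\theta}\na\varphi\le C\theta^{1/2}\|(\varphi,\na\varphi)\|_{L^2(Q_1)} .
\end{equation}

\emph{Compactness.} Suppose that the lemma fails for some $C_0$ and $\theta$. Then there are solutions such that $\|\na\varphi_n\|_{L^2(Q_1)}=1$, $u_n\to0$ uniformly, $(f_n,g_n)\to0$ in $L^2$, and $\osc_{Q_\theta}\na\varphi_n>C_0\theta^{1/2}$.

Fix a nonzero $k\in C_c^\infty(B(0,1))$ with $k\ge0$, and set $c_n(t):=\int k\rho_n\varphi_n/\int k\rho_n$. Poincar\'e's inequality bounds $\varphi_n-c_n$ in $L^2(Q_1)$. By \eqref{lin},
\[
c_n'\int k\rho_n=\int\Bigl(\rho_n(u_n\cdot\na k)(\varphi_n-c_n)-\bigl(\bS(\na\varphi_n)+f_n\bigr)\na k+g_nk\Bigr),
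\]
so $c_n'$ is bounded in $L^2$. After subtracting constants, we may assume that $\varphi_n\rightharpoonup\varphi$ in $L^2(H^1)$. The norm of $\varphi$ in that space is bounded independently of $\theta$ and $C_0$.

Since $\pa_t\rho_n=-\dv(\rho_nu_n)$, a subsequence of $\rho_n$ converges in $C(H^{-1})$ to a function $a$ that is \emph{independent of time}, with $m\le a\le M$. The sequence $\rho_n\varphi_n$ is bounded in $L^2(Q_1)$, and its time derivative is bounded in $L^2(H^{-1})$. By the Aubin--Lions lemma, $\rho_n\varphi_n\to a\varphi$ in $L^2(H^{-1})$. It follows that $a\pa_t\varphi+\cL\varphi=0$, and that $\rho_n|\varphi_n|^2\to a|\varphi|^2$ in the sense of distributions. Expanding $\rho_n|\varphi_n-\varphi|^2$, we conclude that $\varphi_n\to\varphi$ in $L^2_{\rm loc}$.

For a test function $k\ge0$ supported in the interior of $Q_1$, we have
\[
\iint k\,\bS(\na\varphi_n):\na\varphi_n=\frac12\iint\rho_n|\varphi_n|^2\pa_tk-\iint\varphi_n\cdot\bS(\na\varphi_n)\na k+o(1).
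\]
The right-hand side converges to the corresponding expression for $\varphi$, which equals $\iint k\,\bS(\na\varphi):\na\varphi$. By \eqref{coer}, $\na\varphi_n\to\na\varphi$ in $L^2_{\rm loc}$, and hence in $L^1(Q_1)$. This contradicts \eqref{frozen} if $C_0$ is large enough.
\end{proof}

We now prove the proposition. By scaling, we may take $\tau=1$. Multiply $\varphi$ by a smooth cut-off that equals $1$ on $[1/2,1]\times B(x_0,1)$ and is supported in $(3/8,1]\times B(x_0,2)$. Extend the product $\varphi'$ by zero to $(-\infty,1]\times\R^d$. It solves \eqref{lin} with sources $f',g'$ that have the same support and are bounded by $C(|\varphi|+|f|+|g|)$.

Set $E:=|\varphi'|+|f'|+|g'|$ and $\mathcal M_2E:=(\mathcal ME^2)^{1/2}$, where $\mathcal M$ is now the maximal operator over the cylinders $Q_R(t,x)$ with $t\le1$. Fix $\theta$, and let $R_0:=\min(\eps/2,1/4)$ with $\eps$ given by Lemma \ref{l:osc}.

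If $R\le\theta R_0$, we apply the lemma, after rescaling, in $Q_{R/\theta}(t,x)$. If $R>\theta R_0$, the local energy estimate for \eqref{lin} bounds the mean value of $|\na\varphi'|^2$ over $Q_R(t,x)$ by $C_\theta$ times the mean value of $E^2$ over $Q_{2R}(t,x)$. In both cases, the coefficients are needed only near the support of $\varphi'$. The sharp maximal function therefore satisfies
\[
(\na\varphi')^\#\le C\theta^{1/2}\mathcal M_2(\na\varphi')+C_\theta\,\mathcal M_2E .
\]
The Fefferman--Stein theorem $\|f\|_{L^p}\les\|f^\#\|_{L^p}$ holds in this parabolic half-space \cite[Chapter 3]{Kry}, and $\mathcal M_2$ is bounded on $L^p$ because $p>2$. Taking $\theta$ small, we get $\|\na\varphi'\|_{L^p}\les\|E\|_{L^p}$. Raising this to the power $p$ and integrating with respect to $x_0$ completes the proof. \qed

\end{document}
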